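\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\nc}{\newcommand}
\nc{\RR}{\mathbb R}\nc{\CC}{\mathbb C}\nc{\HH}{\mathbb H}
\nc{\G}{\mathsf G}\nc{\Ss}{\mathsf S}\nc{\N}{\mathsf N}
\nc{\ggo}{\mathfrak g}\nc{\ngo}{\mathfrak n}\nc{\rg}{\mathfrak r}\nc{\lgo}{\mathfrak l}
\nc{\kg}{\mathfrak k}\nc{\ag}{\mathfrak a}\nc{\fg}{\mathfrak f}\nc{\bg}{\mathfrak b}
\nc{\mg}{\mathfrak m}\nc{\tg}{\mathfrak t}\nc{\dg}{\mathfrak d}\nc{\sg}{\mathfrak s}
\nc{\cg}{\mathfrak c}\nc{\zg}{\mathfrak z}\nc{\sug}{\mathfrak{su}}\nc{\slg}{\mathfrak{sl}}
\nc{\la}{\langle}\nc{\ra}{\rangle}\nc{\unm}{\tfrac12}\nc{\unc}{\tfrac14}
\nc{\fca}{\mathcal F}\nc{\eca}{\mathcal E}\nc{\cca}{\mathcal C}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ric}{ric}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Aut}{Aut}

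\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{teointro}{Theorem}
\renewcommand{\theteointro}{\Alph{teointro}}
\newtheorem{corintro}[teointro]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}

\title{Lie groups with negative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a solvable Lie group carries a left-invariant metric with negative Ricci curvature if and only if some element of its Lie algebra has positive trace on every non-zero abelian ideal. Together with the absence of compact simple factors, the same condition decides the question for arbitrary Lie groups, up to two explicit exceptions involving small simple subgroups. It is also necessary for a cocompact isometric action on any manifold with negative Ricci curvature.
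\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A real Lie algebra $\ggo$ is called \emph{Ricci negative} if a Lie group with Lie algebra $\ggo$ admits a left-invariant metric with $\ric<0$. This article is about the classification of such Lie algebras and, more generally, of the groups that can act cocompactly on a manifold with negative Ricci curvature.

For other curvature conditions the answers are known. Negative and non-positive sectional curvature were settled by Heintze \cite{Hei74} and Azencott and Wilson \cite{AW76}, and positive Ricci curvature by Milnor \cite{Mil76}. In their proof of the Alekseevskii conjecture, B\"ohm and Lafuente \cite{BL23} showed that homogeneous Einstein spaces with negative scalar curvature are solvmanifolds. The case $\ric<0$ has been studied since \cite{Mil76}, but to our knowledge it has remained open even for solvable groups. Our first main result settles the solvable case.

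\begin{teointro}\label{thm_solv}
A solvable Lie algebra $\ggo$ is Ricci negative if and only if there is $Y\in\ggo$ such that
\begin{equation}\label{eqn_pos}
\tr\big(\ad Y|_I\big)>0\qquad\text{for every non-zero abelian ideal $I$ of }\ggo .
\end{equation}
\end{teointro}

If no such $Y$ exists, Bochner's argument applies to a product of volume densities of Killing fields. Theorem \ref{thm_solv} says that there is no other obstruction. Only finitely many linear functionals occur in \eqref{eqn_pos}, so the criterion is a finite system of linear inequalities.

Dotti \cite{Dot82} proved that unimodular solvable Lie algebras are never Ricci negative. The closest earlier work is by Nikolayevsky and Nikonorov \cite{NN15}. They showed that it is sufficient for the eigenvalues of some $\ad Y$ on the nilradical to have positive real part, and that the corresponding condition on the centre of the nilradical is necessary. They also gave exact criteria for abelian, Heisenberg and standard filiform nilradicals; general filiform nilradicals were treated in \cite{Nik16}. Der\'e and Lauret \cite{DL19} related the problem to the moment map for nilpotent Lie brackets, see also \cite{LW22,Gut22}. As an illustration, suppose that $\ad Y$ has real eigenvalues $a,b,a+b$ on a three-dimensional Heisenberg nilradical. Then \eqref{eqn_pos} becomes $2a+b>0$, $a+2b>0$, in agreement with \cite{NN15}.

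We turn to arbitrary Lie algebras $\ggo=\lgo\ltimes\rg$, with Levi factor $\lgo$, radical $\rg$ and nilradical $\ngo$. An element $Y\in\rg$ satisfying \eqref{eqn_pos} will be called \emph{positive}. An ideal of $\lgo$ is of \emph{spin type} if it is isomorphic to $\sug(2)$ and its standard representation $\CC^2$ occurs in $\rg$.

\begin{teointro}\label{thm_gen}
Suppose that $\lgo$ has no ideal of spin type, and that every non-compact simple ideal of $\ggo$, if there is any, is Ricci negative. Then the following are equivalent:
\begin{enumerate}[(i)]
\item $\ggo$ is Ricci negative;
\item $\ggo$ has no compact simple ideal, and it has a positive element;
\item $\ggo$ has no compact simple ideal, and its radical is Ricci negative.
\end{enumerate}
\end{teointro}

The second hypothesis concerns only simple direct factors of $\ggo$. By the work of Dotti, Leite and Miatello \cite{LD82,DLM84}, non-compact simple Lie algebras are Ricci negative apart from some low-dimensional cases. One of these, $\slg(2,\RR)$, is not Ricci negative \cite{Mil76}; others, such as $\slg(2,\CC)$, are undecided. We do not settle the case where such an algebra is a direct factor, and we do not know whether the hypothesis on spin type can be dropped. Theorem \ref{thm_main} below weakens the latter hypothesis.

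Nikolayevsky and Nikonorov asked whether, for every nilradical, Ricci negativity is governed by linear inequalities on the real parts of the eigenvalues of a single derivation, see \cite{NN15,LW22}. The answer is yes.

\begin{corintro}\label{cor_cone}
Let $\ngo$ be a nilpotent Lie algebra and $\tg$ the Lie algebra of a maximal $\RR$-split torus of $\Aut(\ngo)$. Let $\cca(\ngo)\subset\tg$ be the open convex polyhedral cone of elements with positive trace on every non-zero $\tg$-invariant abelian ideal of $\ngo$. A solvable Lie algebra $\ggo$ with nilradical $\ngo$ is Ricci negative if and only if, for some $Y\in\ggo$, the real semisimple part of $\ad Y|_\ngo$ is $\Aut(\ngo)$-conjugate to an element of $\cca(\ngo)$.
\end{corintro}

The first Ricci negative Lie algebras that are neither solvable nor semisimple were found by Will \cite{Wil17,Wil20}, and large families were constructed by E.~Lauret and Will \cite{ELW22}. The next statement places no restriction on the Levi factor or on its representation.

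\begin{corintro}\label{cor_exp}
Let $\ggo$ be a Lie algebra without simple ideals. If for some $Y\in\rg$ all eigenvalues of $\ad Y|_\ngo$ have positive real part, then $\ggo$ is Ricci negative. If $\ngo$ is abelian, this condition is also necessary.
\end{corintro}

Finally, we drop homogeneity. B\"ohm and Lafuente raised the question of which groups act cocompactly on negative Einstein manifolds, and proved, assuming only $\ric<0$, that a unimodular group doing so is semisimple; see \cite[Thm.~F]{BL23}, \cite{BL25}, and \cite{Dot88} for transitive actions. In the Einstein case, Martinez Wagner \cite{MW26} has since shown that the manifold splits into a homogeneous and a compact factor. For $\ric<0$ we obtain:

\begin{teointro}\label{thm_cocpt}
Let a connected Lie group $\G$ act effectively, isometrically and cocompactly on a connected manifold with $\ric<0$. Then $\ggo$ has a positive element and no compact simple ideal. Conversely, if $\ggo$ has these two properties and $\lgo$ has no ideal of spin type, then some connected Lie group with Lie algebra $\ggo$ acts properly, effectively and transitively by isometries on a manifold with $\ric<0$.
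\end{teointro}

Homogeneous spaces with $\ric<0$ need not be diffeomorphic to a Euclidean space \cite{LD82}. A coarse version of the Alekseevskii conjecture nevertheless holds.

\begin{corintro}\label{cor_qi}
Let a connected Lie group $\G$, whose Levi subgroups have finite centre, act properly, effectively, isometrically and cocompactly on a connected manifold $M$ with $\ric<0$. Then $M$ is quasi-isometric to a simply-connected solvmanifold with $\ric<0$.
\end{corintro}

\subsection{Proof outline of Theorems \ref{thm_solv} and \ref{thm_gen}}

Necessity follows from the maximum principle. For sufficiency we do not use the moment map for the Lie bracket of $\ngo$, as in \cite{DL19,BL23}, but the one for \emph{modules}. Define the slope of a module $U$ to be $\tr(Y|_U)/\dim U$. If $U$ is an abelian ideal with an orthogonal complementary subalgebra, and $Y$ is the mean curvature vector, then the Ricci endomorphism on $U$ is $-K$, where
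\[
K=\unm(Y+Y^*)-\unm\sum_i[e_i,e_i^*]
\]
and $\{e_i\}$ is an orthonormal basis of the subalgebra. By a variant of King's theorem \cite{Kin94}, one can achieve $K>0$ exactly when all submodules of $U$ have positive slope.

This criterion has two uses. It yields a tensor product inequality for slopes, by which \eqref{eqn_pos} forces $\ngo$ to be an iterated extension of abelian layers with positive slopes. It also lets us choose the metric one layer at a time, since adding a sufficiently short layer decreases the Ricci curvature in the previous directions, up to a small error.

It remains to treat the directions transverse to $\ngo$. Elements of $\rg$ with imaginary eigenvalues are handled by a perturbation of uniform size. A compact simple factor of $\lgo$ acts by module endomorphisms on the first layer on which it acts at all. This leaves room to make its action very far from skew-symmetric without changing $K$. Non-compact factors are reduced to compact ones by a contraction along a minimal parabolic subalgebra. The use of degenerations to produce metrics with $\ric<0$ goes back to \cite{NN15,Wil17}.

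\subsection{Organisation of the article}

The obstruction is established in \S\ref{sec_bochner}. In \S\ref{sec_slopes} we relate slopes to inner products, and in \S\ref{sec_filt} we construct the layers. For a compact Levi factor, which includes the solvable case, the metric is prepared in \S\ref{sec_layers} and assembled in \S\ref{sec_metric}. The reduction to this case is in \S\ref{sec_noncpt}, and the main results are deduced in \S\ref{sec_proofs}.

\subsection{Notation}

Lie algebras and modules are real and finite-dimensional. We fix an $\lgo$-invariant complement $\ag$ of $\ngo$ in $\rg$. Since $[\ggo,\rg]\subset\ngo$, we have $[\lgo,\ag]=0$. For an endomorphism $T$ of a Euclidean space we write $S(T)=\unm(T+T^*)$ and $|T|^2=\tr TT^*$, so that
\begin{equation}\label{eqn_ST}
2|S(T)|^2=|T|^2+\tr T^2 .
\end{equation}
By \cite[7.38]{Bes87}, the Ricci curvature of an inner product on $\ggo$ with orthonormal basis $\{e_i\}$ is
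\begin{equation}\label{eqn_ric}
\ric(X,X)=-|S(\ad X)|^2+\unc\sum_{i,j}\la[e_i,e_j],X\ra^2-\la[H,X],X\ra,
\end{equation}
where the mean curvature vector $H$ is defined by $\la H,X\ra=\tr\ad X$. This depends continuously on the bracket. Hence, if the brackets isomorphic to that of $\ggo$ accumulate at a Ricci negative bracket, then $\ggo$ is Ricci negative.

\section{The Bochner obstruction}\label{sec_bochner}

The following computation is well known, cf.~\cite{Dot88,Ron98}.

\begin{lemma}\label{lem_logv}
Let $I\neq0$ be an abelian Lie algebra of Killing fields on a connected Riemannian manifold, with basis $X_1,\dots,X_k$, and set $v_I:=|X_1\wedge\dots\wedge X_k|$. Then $v_I>0$ on an open dense set. If $\ric<0$, then $\Delta\log v_I>0$ wherever $v_I>0$.
\end{lemma}

\begin{proof}
Let $p$ lie in the open dense set where the rank of the evaluation map is locally constant, and let $X\in I$ vanish at $p$. Then $X$ extends to a smooth family of elements of $I$ vanishing at the nearby points. Differentiating shows that $(\nabla X)_p$ takes values in $I\cdot p$. On the other hand, $\nabla_ZX=\nabla_XZ=0$ at $p$ for all $Z\in I$. Being skew-symmetric, $(\nabla X)_p$ vanishes, and so $X=0$. This proves the first claim.

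For the second we may assume that the $X_i$ are orthonormal at $p$. The functions $G_{ij}=\la X_i,X_j\ra$ are constant in the directions of $I$, and $\nabla G_{ij}=-2\nabla_{X_j}X_i$. Thus $\nabla_{X_j}X_i$ is orthogonal to $I\cdot p$, and skew-symmetry gives $|\nabla X_i|^2\geq2\sum_j|\nabla_{X_j}X_i|^2$. Using $\unm\Delta|X_i|^2=|\nabla X_i|^2-\ric(X_i,X_i)$, we obtain at $p$
\[
\Delta\log v_I=\unm\sum_i\Delta G_{ii}-\unm\sum_{i,j}|\nabla G_{ij}|^2\geq-\sum_i\ric(X_i,X_i)>0.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop_nec}
If a connected Lie group $\G$ acts effectively, isometrically and cocompactly on a connected manifold with $\ric<0$, then $\ggo$ has a positive element and no compact simple ideal.
\end{proposition}

\begin{proof}
For an ideal $I$ set $\chi_I(X):=\tr(\ad X|_I)$. This is a sum of traces on composition factors of the adjoint representation, so only finitely many functionals $\chi_I$ occur. They all vanish on $\lgo$. If there is no positive element, then by the separation theorem there are non-zero abelian ideals $I_1,\dots,I_q$ and numbers $c_j>0$ with $\sum_jc_j\chi_{I_j}=0$. Since
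\[
v_I(x\cdot p)=\det(\Ad x|_I)^{-1}\,v_I(p),\qquad x\in\G,
\]
the continuous function $\prod_jv_{I_j}^{c_j}$ is $\G$-invariant. It therefore attains a maximum, which is positive by Lemma \ref{lem_logv}. At that point its logarithm has positive Laplacian, a contradiction.

If $\{X_i\}$ is an orthonormal basis of a compact simple ideal, for the negative of the Killing form, then $f=\sum_i|X_i|^2$ is $\G$-invariant. At its maximum we have $\unm\Delta f\geq-\sum_i\ric(X_i,X_i)>0$, again a contradiction.
\end{proof}

\section{Slopes and inner products on modules}\label{sec_slopes}

Let $\fg$ be a Lie algebra with an inner product and an orthonormal basis $\{e_i\}$, and fix $Y\in\fg$. The \emph{slope} of a non-zero $\fg$-module $U$ is $\tr(Y|_U)/\dim U$. The slopes of the submodules of $U$ form a finite set. For an inner product $h$ on $U$ we define the $h$-self-adjoint endomorphism
\[
K(h):=S(Y)-\unm\sum_i[e_i,e_i^*]\in\End(U).
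\]
If $\pi$ is the orthogonal projection onto a submodule $U'$, then $e_i\pi=\pi e_i\pi$, and so
\begin{equation}\label{eqn_CW}
\tr\big(\pi K(h)\big)=\tr(Y|_{U'})-\unm\sum_i|\pi e_i(1-\pi)|^2 .
\end{equation}
In particular, $K(h)\geq c$ implies that every non-zero submodule has slope at least $c$.

The converse below is a finite-dimensional relative of the theorems of King \cite{Kin94} and Uhlenbeck and Yau \cite{UY86}. Since the term $S(Y)$ is in general not a gradient, we use a fixed point argument.

\begin{proposition}\label{prop_king}
If every non-zero submodule of $U$ has slope $>c$, then there is an inner product $h$ on $U$ with $K(h)\geq c$.
\end{proposition}

\begin{proof}
Fix an inner product $h_0$. For $h_0$-symmetric $W$ set $h_W:=h_0(e^{-W}\cdot,e^{-W}\cdot)$ and
\[
\Phi(W):=e^{-W}K(h_W)\,e^{W}-c .
\]
This is $h_0$-symmetric, and $\Phi(W)+c$ is obtained from $K(h_0)$ by replacing each $X\in\fg$ with $e^{-W}Xe^{W}$. In an orthonormal eigenbasis of $W$, with eigenvalues $w_a$, we have
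\begin{equation}\label{eqn_WPhi}
\tr\big(W\Phi(W)\big)=\tr\big(W(Y-c)\big)+\unm\sum_{i,a,b}(w_b-w_a)\,e^{2(w_b-w_a)}\,(e_i)_{ab}^2 .
\end{equation}

We claim that this is positive for all $W\geq0$ of sufficiently large norm. Otherwise there are $W_\nu\geq0$ with $|W_\nu|\to\infty$ for which it is non-positive. We may assume that $W_\nu/|W_\nu|\to W_\infty$ and that the eigenbases converge. The first term in \eqref{eqn_WPhi} is $O(|W_\nu|)$, and each summand of the second is bounded below. Hence no summand can grow exponentially in $|W_\nu|$. In the limiting basis we therefore have $(e_i)_{ab}=0$ whenever $w^\infty_b>w^\infty_a$. This means that for each $t$ the sum $U^t$ of the eigenspaces of $W_\infty$ with eigenvalue $>t$ is a submodule. Dividing \eqref{eqn_WPhi} by $|W_\nu|$ gives
\[
0\geq\tr\big(W_\infty(Y-c)\big)=\int_0^\infty\tr\big((Y-c)|_{U^t}\big)\,dt>0,
\]
which proves the claim.

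Let $\Omega:=\{W\geq0:|W|\leq\rho\}$ with $\rho$ large, and let $p_\Omega$ be the nearest point projection onto this compact convex set. By Brouwer's theorem, $W\mapsto p_\Omega(W-\Phi(W))$ has a fixed point $W\in\Omega$. It satisfies
\[
\tr\big(\Phi(W)(W'-W)\big)\geq0\qquad\text{for all }W'\in\Omega .
\]
Taking $W'=0$ and using the claim, we get $|W|<\rho$. We may then take $W'=W+P$ for any small $P\geq0$, and conclude that $\Phi(W)\geq0$.
\end{proof}

As for vector bundles, the existence of good metrics controls tensor products.

\begin{corollary}\label{cor_tensor}
If $Y$ has non-positive trace on every quotient module of $V$, then the same holds for $V^{\otimes k}$, $k\geq1$.
\end{corollary}

\begin{proof}
The non-zero submodules of $V^*$ have non-negative slope. So for each $\epsilon>0$ there is an inner product $h$ on $V^*$ with $K(h)\geq-\epsilon$. Since $K(h\otimes h')=K(h)\otimes1+1\otimes K(h')$, we have $K(h^{\otimes k})\geq-k\epsilon$. By \eqref{eqn_CW}, all non-zero submodules of $(V^*)^{\otimes k}$ have non-negative slope. Now dualise.
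\end{proof}

\section{A filtration of the nilradical}\label{sec_filt}

In the next three statements, $\ngo$ may be any nilpotent ideal of a Lie algebra $\ggo$, and $Y\in\ggo$ is any element with $[\ggo,Y]\subset\ngo$. Then $\RR Y+\ngo$ is an ideal of $\ggo$.

\begin{lemma}\label{lem_quot}
Assume that $Y$ has positive trace on every non-zero abelian ideal of $\ggo$ contained in $\ngo$. Let $I\subset\ngo$ be a non-zero ideal of $\ggo$. Then the $\ggo$-module $I/[I,I]$ has a non-zero quotient all of whose non-zero submodules have positive slope.
\end{lemma}

\begin{proof}
The last non-zero term of the lower central series of $I$ is an abelian ideal of $\ggo$, so $Y$ has positive trace on it. The iterated bracket exhibits it as a quotient of a tensor power of $I/[I,I]$. By Corollary \ref{cor_tensor}, $I/[I,I]$ has a quotient on which $Y$ has positive trace. Let $U$ be one of least dimension. For a non-zero submodule $U'$ we have $\tr(Y|_{U/U'})\leq0$, and hence $\tr(Y|_{U'})>0$.
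\end{proof}

\begin{lemma}\label{lem_transfer}
Let $U\neq0$ be a subquotient of the $\ggo$-module $\ngo$. The least slope of an $(\RR Y+\ngo)$-submodule of $U$ is attained by a $\ggo$-submodule.
\end{lemma}

\begin{proof}
Let $c$ be the least slope, and set $\varphi(U'):=\tr((Y-c)|_{U'})\geq0$ for $(\RR Y+\ngo)$-submodules $U'$. Since
\[
\varphi(U'+U'')+\varphi(U'\cap U'')=\varphi(U')+\varphi(U''),
\]
there is a unique largest submodule $U_0$ with $\varphi(U_0)=0$. For $X\in\ggo$, the space $e^XU_0$ is again an $(\RR Y+\ngo)$-submodule. It has the same slope as $U_0$, because $e^{-\ad X}Y-Y$ lies in $\ngo$ and so acts nilpotently. Thus $e^XU_0=U_0$.
\end{proof}

\begin{proposition}\label{prop_equiv}
The following are equivalent:
\begin{enumerate}[(a)]
\item $Y$ has positive trace on every non-zero abelian ideal of $\ggo$ contained in $\ngo$;
\item $Y$ has positive trace on every non-zero $\ad Y$-invariant ideal of $\ngo$.
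\end{enumerate}
\end{proposition}

\begin{proof}
Clearly (b) implies (a). If (a) holds, then by Lemma \ref{lem_quot} and induction on the dimension, $Y$ has positive trace on every non-zero ideal of $\ggo$ contained in $\ngo$. Lemma \ref{lem_transfer} for $U=\ngo$ gives (b).
\end{proof}

From now on $\ngo$ is again the nilradical, which contains all abelian ideals. Condition (b) involves only the derivation $\ad Y|_\ngo$. Hence
\begin{equation}\label{eqn_rad}
Y\in\rg\text{ is positive for }\ggo\iff Y\text{ is positive for }\rg .
\end{equation}
Positivity depends only on $Y$ modulo $\ngo$, so we may take $Y\in\ag$.

The action of $\rg$ on $V:=\ngo/[\ngo,\ngo]$ commutes with that of $\ggo$. Let $V_+\subset V$ be the sum of the generalised eigenspaces of $Y$ for eigenvalues with positive real part. It is a direct summand of the $\ggo$-module $V$.

\begin{assumption}\label{as_main}
The Lie algebra $\ggo\neq0$ has no simple ideals, $Y\in\ag$ is positive, and every ideal of $\lgo$ of spin type acts non-trivially on $V_+$.
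\end{assumption}

Having no simple ideals means that $\lgo$ acts faithfully on $\rg$. By complete reducibility, it then acts faithfully on $\ngo$ and on $V$. Our existence result is the following.

\begin{theorem}\label{thm_main}
Under Assumption \ref{as_main}, $\ggo$ is Ricci negative.
\end{theorem}

The metric will be adapted to the filtration provided by the next proposition.

\begin{proposition}\label{prop_filt}
Under Assumption \ref{as_main} there are ideals $\ngo=I_0\supsetneq I_1\supsetneq\dots\supsetneq I_m=0$ of $\ggo$, with $[I_{j-1},I_{j-1}]\subset I_j$, such that the layers $U_j:=I_{j-1}/I_j$ satisfy:
\begin{enumerate}[(i)]
\item every non-zero $\rg$-submodule of $U_j$ has positive slope;
\item $U_1$ is a semisimple $\rg$-module, and every ideal of $\lgo$ of spin type acts non-trivially on it.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem_quot}, $V_+\neq0$. Let $\mathcal J$ be the nilradical of the commutative algebra generated by $\rg$ in $\End(V_+)$, and set $U_1:=V_+/\mathcal JV_+$. This is a quotient of the $\ggo$-module $V$, it is semisimple over $\rg$, and it satisfies (i). As $\mathcal J$ is nilpotent and commutes with $\lgo$, each $\lgo$-isotypic component of $V_+$ has non-zero image in $U_1$. This gives (ii). The remaining layers are obtained by applying Lemma \ref{lem_quot} to $I_1,I_2,\dots$ in turn, and they satisfy (i) by Lemma \ref{lem_transfer}.
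\end{proof}

\section{The inner products on the layers}\label{sec_layers}

In this section and the next we work under Assumption \ref{as_main}, and suppose in addition that $\lgo=\kg$ is compact. In the solvable case $\kg=0$, and \S\ref{sec_cpt} can be skipped.

Choosing $\kg$-invariant complements, we identify the layers with subspaces of $\ngo$. Then
\[
\rg_j:=\rg/I_j=\ag\oplus U_1\oplus\dots\oplus U_j,\qquad\ggo_j:=\ggo/I_j=\kg\ltimes\rg_j .
\]
The layer $U_j$ is an abelian ideal of $\ggo_j$ and a module over $\ggo_{j-1}$. By Proposition \ref{prop_equiv} we have $\tr\ad Y=\tr(\ad Y|_\ngo)>0$. We can therefore fix an inner product on $\ag$ with
\begin{equation}\label{eqn_HY}
\la Y,A\ra=\tr\ad A\qquad\text{for all }A\in\ag .
\end{equation}
An inner product on $\rg_j$ is \emph{admissible} if it extends this one and makes the above decomposition orthogonal. An admissible inner product on $\rg_{j-1}$ defines the operator $K(h)$ on $U_j$.

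\subsection{Imaginary eigenvalues}

Refine the socle series of the $\rg$-module $U_j$ by the isotypic decomposition of its factors, and let $\fca_j$ be the set of successive quotients. The resulting filtration is invariant under $\End_\rg(U_j)$. It is also invariant under $\kg$, because $\ngo$ acts trivially on irreducible subquotients and $\kg$ acts trivially on $\rg/\ngo$. On each $F\in\fca_j$, an element $X\in\rg$ acts as
\[
\alpha_F(X)+\theta_F(X)\,J_F ,
\]
where $\alpha_F,\theta_F$ are linear functionals vanishing on $\ngo$. If $\theta_F\neq0$, then $J_F$ is a complex structure commuting with $\kg$ and with $\End_\rg(U_j)$. If $\theta_F=0$, the second term is absent. An inner product on $U_j$ induces one on each $F$, and for $X\in\ggo$ we have
\begin{equation}\label{eqn_blocks}
|S(X|_{U_j})|^2\geq\sum_{F\in\fca_j}|S(X|_F)|^2 .
\end{equation}

\begin{lemma}\label{lem_unif}
There is $c>0$ with the following property. For every $j$ and every admissible inner product on $\rg_{j-1}$, there is an inner product $h$ on $U_j$ such that
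\begin{equation}\label{eqn_good}
K(h)\geq c,\qquad|S(J_F)|\geq c\quad\text{for all }F\in\fca_j\text{ with }\theta_F\neq0 .
\end{equation}
\end{lemma}

\begin{proof}
Choose $c_0>0$ such that all non-zero $\rg$-submodules of all layers have slope $>2c_0$. Proposition \ref{prop_king} gives $h$ with $K(h)\geq2c_0$. Let $\{e_i\}$ be an orthonormal basis of $\rg_{j-1}$ consisting of a fixed orthonormal basis of $\ag$ and of vectors in $\ngo/I_{j-1}$.

We first bound the operators $e_i$ on $(U_j,h)$, independently of the inner product on $\rg_{j-1}$. By Lie's theorem they are upper triangular in some unitary basis of $U_j\otimes\CC$. Their diagonal entries are the eigenvalues of the fixed basis vectors of $\ag$, or zero. Let $\pi$ be the projection onto the span $U'$ of an initial segment of the unitary basis. The complex version of \eqref{eqn_CW} and $K(h)\geq0$ give
\[
\sum_i|\pi e_i(1-\pi)|^2\leq2\operatorname{Re}\tr(Y|_{U'}),
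\]
and the right-hand side is a sum of eigenvalues of $2Y$, up to taking real parts. Every entry above the diagonal occurs in such a block. This proves the bound.

Consequently there is a uniform $\epsilon>0$ such that $K(h(q\,\cdot,q\,\cdot))\geq c_0$ whenever $|q-1|\leq\epsilon$. We take $q$ block diagonal for the $h$-orthogonal splitting of $U_j$ into the spaces $F\in\fca_j$. For a complex structure $J$ on a Euclidean space, and small $\epsilon'>0$, set
\[
\sigma(J):=\max\{|S(qJq^{-1})|:|q-1|\leq\epsilon'\}.
\]
This function is continuous. It is positive, since stretching a vector $v$ but not $Jv$ destroys the skew-symmetry of $J$. By \eqref{eqn_ST} the set $\{J:|S(J)|\leq1\}$ is compact, and outside of it $\sigma\geq1$. Hence $\sigma$ has a positive lower bound depending only on $\epsilon'$ and the dimension. Applying this to each block proves the lemma.
\end{proof}

\subsection{Compact directions}\label{sec_cpt}

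Let $\kg_j$ be the sum of the simple ideals of $\kg$ which act trivially on $U_1,\dots,U_{j-1}$ and non-trivially on $U_j$. Then $\kg=\bigoplus_j\kg_j$, and $\kg_j$ acts faithfully on $U_j$. Since $[\kg_j,\rg]\subset I_{j-1}$, it acts on $U_j$ by $\rg$-module endomorphisms.

\begin{lemma}\label{lem_W}
There is an $\RR$-diagonalisable $W_j\in\End_\rg(U_j)$, commuting with $\kg_i$ for $i\neq j$, such that the subalgebra
\[
\bg_j:=\{Z\in\kg_j:\ e^{sW_j}Ze^{-sW_j}\text{ stays bounded in }\End(U_j)\text{ as }s\to+\infty\}
\]
contains no non-zero ideal of $\kg_j$.
\end{lemma}

\begin{proof}
For $j\geq2$, let $\eca\subset\End_\rg(U_j)$ be the unital associative algebra generated by $\kg_j$. It is semisimple, because $\kg_j$ acts completely reducibly. For $j=1$, let $\eca:=\End_\rg(U_1)$. By Proposition \ref{prop_filt}(ii) this is a product of matrix algebras over $\RR$ and $\CC$. In both cases $\eca$ contains $\kg_j$ and commutes with $\kg_i$ for $i\neq j$.

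Write $1=p_1+\dots+p_q$ as a sum of primitive orthogonal idempotents of $\eca$, and set $W_j:=\sum_aa\,p_a$. Each $D_a:=p_a\eca p_a$ is isomorphic to $\RR$, $\CC$ or $\HH$, and
\[
\bg_j=\{Z\in\kg_j:\ p_aZp_b=0\text{ for }a>b\}.
\]
The map $Z\mapsto(p_aZp_a)_a$ is a Lie algebra homomorphism on $\bg_j$ with nilpotent kernel. Thus a simple ideal $\sg$ of $\kg_j$ contained in $\bg_j$ embeds into some $D_a$. This forces $D_a=\HH$, and in particular $j\geq2$. Moreover $\sg\cong\sug(2)$, and $\sg$ acts on the subquotient $p_aU_j$ as a sum of copies of $\CC^2$. So $\sg$ is of spin type, and Proposition \ref{prop_filt}(ii) gives $\sg\subset\kg_1$, a contradiction.
\end{proof}

\begin{lemma}\label{lem_ricb}
Let $\bg$ be a subalgebra of a compact semisimple Lie algebra $\kg'$, containing no non-zero ideal of $\kg'$. Then $\kg'$ has an inner product with $\ric(Z,Z)<0$ for all $Z\in\bg\setminus\{0\}$.
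\end{lemma}

\begin{proof}
Let $\bg^\perp$ be the orthogonal complement for the Killing form. The kernel of the action of $\bg$ on $\bg^\perp$ is an ideal of $\kg'$, so this action is faithful. In a Killing-orthonormal basis of $\bg^\perp$ it is given by skew-symmetric matrices, and a non-zero skew-symmetric matrix is not triangular. Rescale the $a$-th basis vector by $e^{sa}$ and declare the new basis orthonormal. By \eqref{eqn_ST}, as $s\to\infty$ we have $|S(\ad Z|_{\bg^\perp})|^2\to\infty$, uniformly on the unit sphere of $\bg$. Fix an inner product on $\bg$, and then $s$ so large that
\[
\ric_\bg(Z,Z)-|S(\ad Z|_{\bg^\perp})|^2<0\qquad\text{for all }Z\in\bg\setminus\{0\}.
\]
Now multiply the inner product on $\bg$ by $\epsilon^2$, keeping $\bg\perp\bg^\perp$. Since $[\bg,\bg^\perp]\subset\bg^\perp$, and $\kg'$ and $\bg$ are unimodular, formula \eqref{eqn_ric} shows that $\ric_{\kg'}(Z,Z)$ equals the above expression up to $O(\epsilon^4)$.
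\end{proof}

We fix the $W_j$, and on each $\kg_j$ an inner product given by Lemma \ref{lem_ricb} for $\bg=\bg_j$. We give $\kg$ the product inner product. After decreasing the constant $c$ of Lemma \ref{lem_unif}, we have
\begin{equation}\label{eqn_ricb}
\ric_\kg(Z,Z)\leq-c\,|Z|^2\qquad\text{for all }Z\in\bg_j\text{ and all }j .
\end{equation}
Given an admissible inner product on $\rg_j$, we norm $\ggo_j=\kg\oplus\rg_j$ as an orthogonal sum. The $\kg_j$-component of a vector $X$ is denoted by $Z_j$.

\begin{proposition}\label{prop_layer}
For every $\eta>0$ and every admissible inner product on $\rg_{j-1}$, there is an inner product $h$ on $U_j$ satisfying \eqref{eqn_good} and
\begin{equation}\label{eqn_break}
\ric_\kg(Z_j,Z_j)-\unm|S(X|_{U_j})|^2\leq-c\,|Z_j|^2+\eta\,|X|^2\qquad\text{for all }X\in\ggo_{j-1}.
\end{equation}
\end{proposition}

\begin{proof}
Let $h$ be given by Lemma \ref{lem_unif}, and set $h_s:=h(e^{sW_j}\cdot,e^{sW_j}\cdot)$. Since $e^{sW_j}$ is an $\rg$-module automorphism, $h_s$ satisfies \eqref{eqn_good} for all $s$. The operator $X$ on $(U_j,h_s)$ is isometrically conjugate to
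\[
e^{sW_j}Z_je^{-sW_j}+(X-Z_j)
\]
on $(U_j,h)$. Consider the compact set of unit vectors $X$ with $\ric_\kg(Z_j,Z_j)+c|Z_j|^2\geq\eta$. On this set $Z_j\notin\bg_j$, by \eqref{eqn_ricb}. So the norm of the displayed operator tends to infinity as $s\to\infty$, uniformly on this set. The trace of its square does not depend on $s$, and by \eqref{eqn_ST} its symmetric part also tends to infinity. Hence \eqref{eqn_break} holds on this set for large $s$. For all other unit vectors it holds trivially.
\end{proof}

\section{The Ricci curvature is negative}\label{sec_metric}

We now prove Theorem \ref{thm_main} for a compact Levi factor. Given an admissible inner product on $\rg_j$ with orthonormal basis $\{e_a\}$, define a quadratic form on $\ggo_j$ by
\[
P_j(X):=-|S(\ad X|_{\rg_j})|^2+\unc\sum_{a,b}\la[e_a,e_b],X_\rg\ra^2-\la[Y,X_\rg],X_\rg\ra ,
\]
where $X=Z+X_\rg$ with $Z\in\kg$ and $X_\rg\in\rg_j$. Notice that $P_0=0$.

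\begin{lemma}\label{lem_R}
If $\ric_\kg(Z,Z)+P_m(X)$ is negative definite on $\ggo$ for some admissible inner product on $\rg=\rg_m$, then $\ggo$ is Ricci negative.
\end{lemma}

\begin{proof}
Give $\ggo$ the orthogonal sum of $R^2\la\cdot,\cdot\ra_\kg$ and $\la\cdot,\cdot\ra_\rg$. The functional $\tr\ad$ vanishes on $\kg$ and on $\ngo$, so $H=Y$ by \eqref{eqn_HY}. Also $[Y,\kg]=0$. In \eqref{eqn_ric}, the terms involving only $\kg$ add up to $\ric_\kg(Z,Z)$ for every $R$. The block $\kg\to\rg$ of $\ad X$, and the brackets of unit vectors of $\kg$ with $\rg$, are $O(R^{-1})$. Hence $\ric(X,X)\to\ric_\kg(Z,Z)+P_m(X)$ as $R\to\infty$.
\end{proof}

\begin{lemma}\label{lem_ext}
Let $\eta>0$, let $\rg_{j-1}$ carry an admissible inner product, and let $h$ be an inner product on $U_j$. Extend the former to $\rg_j$ by using $\delta^2h$ on $U_j$. If $\delta>0$ is small enough, then for all $X'\in\ggo_{j-1}$ and $u\in U_j$ we have
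\[
P_j(X'+u)\leq P_{j-1}(X')-|S(X'|_{U_j})|^2-\la K(h)u,u\ra+\eta\,|X'+u|^2 .
\]
\end{lemma}

\begin{proof}
The Lie algebra $\ggo_j$ is the extension of $\ggo_{j-1}$ by the module $U_j$ with some cocycle $\omega$. Rescaling $U_j$ identifies $(\omega,\delta^2h)$ isometrically with $(\delta\omega,h)$. By continuity, it suffices to show that for $\omega=0$ there is equality with $\eta=0$.

In that case, let $\{e_a\}$ be an orthonormal basis of $\rg_{j-1}$. The operator $\ad(X'+u)$ on $\rg_{j-1}\oplus U_j$ has diagonal blocks $\ad X'|_{\rg_{j-1}}$ and $X'|_{U_j}$, and one off-diagonal block $e_a\mapsto-e_au$. The three terms of $P_j(X'+u)$ thus exceed those of $P_{j-1}(X')$ by
\[
-|S(X'|_{U_j})|^2-\unm\sum_a|e_au|^2,\qquad\unm\sum_a|e_a^*u|^2,\qquad-\la Yu,u\ra,
\]
respectively. Their sum is $-|S(X'|_{U_j})|^2-\la K(h)u,u\ra$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main} for compact $\lgo$]
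Let $\eta>0$. For $j=1,\dots,m$ in turn, choose $h$ on $U_j$ by Proposition \ref{prop_layer}, and then its scale by Lemma \ref{lem_ext}. Neither \eqref{eqn_good} nor \eqref{eqn_break} depends on the scale. This produces an admissible inner product on $\rg$. Write $X=Z+A+u$ according to $\ggo=\kg\oplus\ag\oplus\ngo$, and set $\fca:=\bigcup_j\fca_j$. Summing over $j$ and using \eqref{eqn_blocks}, we obtain
\begin{equation}\label{eqn_final}
\ric_\kg(Z,Z)+P_m(X)\leq-c\,|Z|^2-c\,|u|^2-\unm\sum_{F\in\fca}|S(X|_F)|^2+2m\eta\,|X|^2 .
\end{equation}
The constant $c$ and the inner products on $\kg$ and $\ag$ do not depend on $\eta$. By Lemma \ref{lem_R}, it is enough to show that the right-hand side is negative definite for some $\eta$.

Suppose not. Then there are $\eta_\nu\to0$ and unit vectors $X_\nu=Z_\nu+A_\nu+u_\nu$, for the corresponding inner products, such that
\[
|Z_\nu|\to0,\qquad|u_\nu|\to0,\qquad|S(X_\nu|_F)|\to0\quad\text{for all }F\in\fca .
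\]
We may assume that $A_\nu$ converges to a unit vector $A\in\ag$. On $F$, the vector $X_\nu$ acts as $Z_\nu+\alpha_F(A_\nu)+\theta_F(A_\nu)J_F$. Taking traces gives $\alpha_F(A)=0$ for all $F$. Since $A\notin\ngo$, the operator $\ad A$ is not nilpotent on $\ngo$. So there is an $F$ with $\theta:=\theta_F(A)\neq0$.

Let $T_\nu$ and $J_\nu$ be the matrices of $X_\nu|_F$ and $J_F$ in an orthonormal basis for the $\nu$-th inner product on $F$. They commute. The eigenvalues of $Z_\nu|_F$ tend to zero, so on the $\pm i$-eigenspace of $J_\nu$ the eigenvalues of $T_\nu$ tend to $\pm i\theta$. By \eqref{eqn_ST} the $T_\nu$ are bounded. A subsequence converges to a skew-symmetric matrix $T$ with eigenvalues $\pm i\theta$.

For large $\nu$, the eigenprojections of $J_\nu$ are the spectral projections of $T_\nu$ for small discs around $\pm i\theta$. These converge to the eigenprojections of $T$. Hence $J_\nu\to T/\theta$, and $S(J_\nu)\to0$. This contradicts \eqref{eqn_good}.
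\end{proof}

\section{Reduction to a compact Levi factor}\label{sec_noncpt}

Let $(\ggo,Y)$ satisfy Assumption \ref{as_main}, and write $\lgo=\kg\oplus\lgo'$ with $\kg$ compact and $\lgo'$ of non-compact type. Consider a restricted root space decomposition \cite[Ch.~VI, \S4]{Kna02}
\[
\lgo'=\ngo^-\oplus\mg\oplus\ag'\oplus\ngo^+,
\]
where $\ag'$ is maximal split abelian and $\mg$ is its compact centraliser. Fix $T\in\ag'$ with $\ad T$ positive on $\ngo^+$ and negative on $\ngo^-$. The subalgebra $\mg\oplus\ag'$ acts faithfully on $\ngo^+$. Indeed, the kernel is invariant under the Cartan involution, so it also centralises $\ngo^-$, and $\ngo^\pm$ generate $\lgo'$.

Let $\fg:=(\kg\oplus\mg\oplus\ag'\oplus\ngo^-)\ltimes\rg\subset\ggo$, and define
\[
\hat\ggo:=\fg\ltimes\ngo^+ .
\]
Here $\ngo^+$ is made abelian, $\mg\oplus\ag'$ acts on it by the adjoint action, and $\kg$, $\ngo^-$ and $\rg$ act trivially.

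\begin{lemma}\label{lem_degen}
If $\hat\ggo$ is Ricci negative, then so is $\ggo$.
\end{lemma}

\begin{proof}
Rescaling the summand $\ngo^+$ of $\ggo=\fg\oplus\ngo^+$, the bracket of $\ggo$ degenerates to that of $\fg\ltimes(\ggo/\fg)$, where $\ggo/\fg\cong\ngo^+$ is an abelian ideal. This is the In\"on\"u--Wigner contraction. Both $\kg$ and $\rg$ act trivially on $\ggo/\fg$. Conjugating the action of $\fg$ on $\ggo/\fg$ by $e^{sT}$ does not change the isomorphism class. It fixes the action of $\mg\oplus\ag'$, and sends that of $\ngo^-$ to zero as $s\to\infty$. The limit is $\hat\ggo$. Now apply twice the remark following \eqref{eqn_ric}.
\end{proof}

\begin{lemma}\label{lem_hat}
The Lie algebra $\hat\ggo$ has a compact Levi factor. For small $\epsilon>0$, it satisfies Assumption \ref{as_main} with $\hat Y:=Y+\epsilon T$.
\end{lemma}

\begin{proof}
The subalgebra $\kg\oplus[\mg,\mg]$ is a compact Levi factor. It acts faithfully on the radical, since $\kg$ acts faithfully on $\rg$ and trivially on $\ngo^+$, while $\mg$ acts faithfully on $\ngo^+$. Thus $\hat\ggo$ has no simple ideals. The subalgebra $\zg(\mg)\oplus\ag'$ acts faithfully and semisimply on $\ngo^+$, and no non-zero element of $\ag$ is nilpotent on $\ngo$. Hence the nilradical of $\hat\ggo$ is
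\[
\hat\ngo=\ngo^-\oplus\ngo\oplus\ngo^+ ,
\]
and $\hat Y$ lies in its complement $\zg(\mg)\oplus\ag'\oplus\ag$ in the radical.

We show that $\hat Y$ is positive. Let $I\subset\hat\ngo$ be a non-zero abelian ideal of $\hat\ggo$. Suppose first that $I\cap\ngo\neq0$. Since $[Y,\hat\ngo]\subset\ngo$, Proposition \ref{prop_equiv}(b) gives
\[
\tr(\ad Y|_I)=\tr(\ad Y|_{I\cap\ngo})>0 .
\]
The traces of $Y$ and $T$ on ideals take finitely many values. So for small $\epsilon$, $\hat Y$ has positive trace on all such $I$.

Suppose next that $I\cap\ngo=0$. Then $[I,\rg]\subset I\cap\ngo=0$. Hence for $x\in I$, the component of $x$ in $\ngo^-\oplus\ngo$ lies in the centraliser $\cg$ of $\rg$ in $\ggo$. The intersection $\cg\cap\rg$ is an abelian ideal of $\ggo$ on which $Y$ acts trivially, so it vanishes. Thus $\cg$ is a semisimple ideal of $\ggo$, and $\cg=0$ by assumption. We conclude that $I\subset\ngo^+$, where $\hat Y$ acts as $\epsilon T$ and has positive eigenvalues.

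It remains to consider ideals of spin type. Let $\hat V:=\hat\ngo/[\hat\ngo,\hat\ngo]$. The modules $\ngo^+$ and $V_+/\ngo^-V_+$ are quotients of $\hat V$. For small $\epsilon$, all eigenvalues of $\hat Y$ on them have positive real part, so they are quotients of $\hat V_+$. Every simple ideal of $[\mg,\mg]$ acts non-trivially on $\ngo^+$. An ideal of $\kg$ that is of spin type for $\hat\ggo$ is also of spin type for $\ggo$, and so acts non-trivially on $V_+$. It then acts non-trivially on $V_+/\ngo^-V_+$, because $\ngo^-$ acts nilpotently and commutes with it.
\end{proof}

Lemmas \ref{lem_degen} and \ref{lem_hat}, together with \S\ref{sec_metric}, complete the proof of Theorem \ref{thm_main}.

\section{Proofs of the main results}\label{sec_proofs}

\begin{proof}[Proof of Theorem \ref{thm_solv}]
Necessity is Proposition \ref{prop_nec}, applied to the action of a Lie group on itself. Sufficiency is Theorem \ref{thm_main} with $\lgo=0$.
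\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_gen}]
Proposition \ref{prop_nec} shows that (i) implies (ii). By \eqref{eqn_rad} and Theorem \ref{thm_solv}, conditions (ii) and (iii) are equivalent.

Assume (ii), and write $\ggo=\lgo_0\oplus\ggo'$, where $\lgo_0$ is the sum of the simple ideals of $\ggo$. Then $\ggo'$ has radical $\rg$ and no simple ideals. If non-zero, it is Ricci negative by \eqref{eqn_rad} and Theorem \ref{thm_main}. The simple ideals of $\lgo_0$ are non-compact, hence Ricci negative by hypothesis. A product metric gives (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_cone}]
Call a derivation $D$ of $\ngo$ \emph{good} if it has positive trace on every non-zero $D$-invariant ideal of $\ngo$. By Theorem \ref{thm_solv} and Proposition \ref{prop_equiv}, $\ggo$ is Ricci negative if and only if $\ad Y|_\ngo$ is good for some $Y\in\ggo$.

Let $\dg$ be any abelian algebra of derivations containing $D$. Proposition \ref{prop_equiv}, applied to $\dg\ltimes\ngo$, shows that $D$ is good if and only if it has positive trace on all non-zero $\dg$-invariant abelian ideals. Take first for $\dg$ the span of $D$ and its real semisimple part $D_\RR$. These two derivations have the same trace on each $\dg$-invariant subspace, so $D$ is good if and only if $D_\RR$ is. Taking $\dg=\tg$, we see that the good elements of $\tg$ are those of $\cca(\ngo)$. This cone is defined by finitely many inequalities, since each trace is a sum of weights. Finally, $D_\RR$ is conjugate into $\tg$, by the conjugacy of maximal split tori \cite[Thm.~15.14]{Bor91}.
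\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_exp}]
Such a $Y$ is positive, and $V_+=V$. Since $\lgo$ acts faithfully on $V$, Theorem \ref{thm_main} applies. Conversely, let $\ggo$ be Ricci negative with $\ngo$ abelian. By Propositions \ref{prop_nec} and \ref{prop_equiv}, some $Y\in\rg$ has positive trace on every non-zero $\ad Y$-invariant subspace of $\ngo$. Hence all its eigenvalues on $\ngo$ have positive real part.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_cocpt}]
The first assertion is Proposition \ref{prop_nec}. For the second, write $\ggo=\lgo_0\oplus\ggo'$ as above. Let $\mathsf L_0$ be the adjoint group of $\lgo_0$ and $\mathsf L_0/\mathsf K_0$ its symmetric space, which is of non-compact type. Let $\G'$ be a connected Lie group with Lie algebra $\ggo'$, endowed with a metric given by Theorem \ref{thm_main}. Then $\mathsf L_0\times\G'$ acts as required on $\mathsf L_0/\mathsf K_0\times\G'$.
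\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_qi}]
The quotient of $\G$ by its radical is semisimple with finite centre, so the solvable factor of its Iwasawa decomposition is cocompact. The preimage $\Ss_1\leq\G$ of that factor is closed, connected, solvable and cocompact. By Proposition \ref{prop_nec}, its Lie algebra has a positive element, and therefore trivial centre.

The maximal compact subgroup of the nilradical $\N_1$ of $\Ss_1$ is a torus which is normal, hence central, in $\Ss_1$. It is thus trivial, and $\N_1$ is simply-connected. The abelian group $\Ss_1/\N_1$ is the product of a torus and some $\RR^k$. The preimage $\Ss$ of $\RR^k$ is a closed, cocompact, simply-connected solvable subgroup of $\G$.

By Proposition \ref{prop_nec} and Theorem \ref{thm_solv}, $\Ss$ carries a left-invariant metric with $\ric<0$. It acts properly and cocompactly on $M$, so any orbit map $\Ss\to M$ is a quasi-isometry.
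\end{proof}

\end{document}
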